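# Bayesian Analysis for Over-parameterized Linear Model with Deterministic Design: Spectral Universality and Gaussian Approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** With a Gaussian prior, the posterior of a high-dimensional linear model is Gaussian and its risk depends only on the spectrum of the design. We show how both facts extend to non-Gaussian priors, for complex coefficients with an i.i.d. circularly symmetric prior. First, for every deterministic design with delocalized spectral measure, the mutual information converges to the replica-symmetric formula at every noise level. The design needs no randomness, and the fixed point need not be unique. We also identify the posterior covariance with a ridge resolvent. Second, we prove a Bernstein–von Mises theorem that assumes nothing about the singular vectors of the design. For a smooth prior, with arbitrarily weak side information and at most noise levels, the posterior of any linear functional is close to a Gaussian convolved with the posterior of a bounded number of coefficients. The first result is derived from the second.

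## 1. Introduction

### 1.1. Overview

We study the linear model
$$
y=X\theta+z,\qquad X\in\mathbb C^{n\times p},\quad z\sim CN(0,I_n),\tag{1}
$$
where the coordinates of $\theta$ are drawn independently from a prior $\pi$. The design $X$ is deterministic, and the noise level is absorbed into it. We allow $p>n$, and $\theta$ may have of order $p$ non-zero entries.

In this non-sparse regime, the frequentist theory of ridge and ridgeless regression is organized around the spectrum of the covariates [BLLT20]. Wakayama and Imaizumi [WI23] brought that viewpoint to Bayesian inference. For a truncated Gaussian prior on the leading principal components, they gave spectral bounds on the posterior risk and a Gaussian approximation to the posterior. Their work raises two general questions. Does the spectrum determine the posterior risk when the prior is not Gaussian? In what sense is the posterior still Gaussian?

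The replica method predicts an exact answer to the first question for rotationally invariant random designs [TUK06, TCVS13]. The prediction is believed to hold whenever the singular vectors are sufficiently generic. Li, Fan, Sen and Wu [LFSW24] state this universality of the mutual information and Bayes risk as an open question.

We answer both questions for circularly symmetric priors, through three results.

(i) The replica formula holds for every design such that each power of $X^*X$ is entrywise close to a multiple of the identity. An example is any equal-norm tight frame with vanishing coherence and fixed redundancy.

(ii) For arbitrary singular vectors, the non-Gaussian part of the posterior of a linear functional comes from a bounded number of coordinates.

(iii) For arbitrary singular vectors, the expected posterior covariance is that of a generalized ridge regression with a nearly sparse penalty matrix.

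### 1.2. Related Works

For i.i.d. Gaussian designs, the replica formula was proved in [RP19, BKM+19]. [BMMK18] treated designs with a Gaussian factor. [LFSW24] treated rotationally invariant designs under a high-temperature condition. [TCVS13] derived the prediction for the complex Bernoulli–Gaussian prior, which our assumptions cover.

Universality beyond such ensembles has been shown for iterative algorithms [DLS23, WZF24, GJKP26] and for strongly convex regularized least squares [DSL24]. These results follow an algorithm for finitely many steps. They do not determine the posterior when there are several fixed points and the algorithm stops at the wrong one.

[Gho99, Bon11] proved Bernstein–von Mises theorems in growing dimension with $p\ll n$. In the proportional regime, [LDM25] obtained posterior central limit theorems at low signal-to-noise ratio.

We use several earlier ideas. The decomposition of Wiener chaoses into asymptotically Gaussian factors is due to [NP05, DS14, HMP24]. Monotonicity of the effective precision is the single-crossing property of [GWSV11, BPPS13]. Result (iii) is a rigorous form of the locality of the self-energy assumed in [MV89, OW01]. Our two interpolations are inspired by the coherent potential approximation [Sov67], Hopf formulas for inference [CMX22], adaptive interpolation [BM19], and free independence in ultraproducts [Pop14].

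### 1.3. Notation

For a $p\times p$ matrix $B$, put $\tau(B)=p^{-1}\operatorname{tr}B$ and $\|B\|_2=\tau(B^*B)^{1/2}$. For $B\succ0$, put $\operatorname{ld}B=\tau(\log B)$. The operator norm is $\|B\|$, and scalars are identified with multiples of the identity. The Euclidean norm is $|v|$ and the standard basis is $(\mathbf e_j)$. A vector is $k$-sparse if it has at most $k$ non-zero entries. The bounded-Lipschitz distance is $d_{BL}$.

## 2. Setup

### 2.1. Prior

**Assumption 1.** The prior $\pi$ on $\mathbb C$ is invariant under rotations, and $\rho=E|\theta_1|^2\in(0,\infty)$.

This allows spike-and-slab, heavy-tailed and constant-modulus priors. We call $\pi$ *regular* if it is the law of $f(\xi)$, where $\xi\sim CN(0,1)$ and $f$ is a smooth diffeomorphism of $\mathbb C$ that commutes with rotations and is the identity outside a compact set. Smoothing the radial quantile function shows that regular priors are $W_2$-dense among the priors of Assumption 1.

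### 2.2. Effective Precision

Model (1) depends on $X$ only through $J=X^*X$. For $K\succeq0$, let $\hat\theta$ be the posterior mean given $K^{1/2}\theta+z$, and define
$$
I(K)=\tfrac1p I(\theta;K^{1/2}\theta+z),\qquad C(K)=E(\theta-\hat\theta)(\theta-\hat\theta)^*,\qquad A(K)=C(K)^{-1}-K .
$$
We call $A(K)$ the *effective precision*. It is the precision of the Gaussian prior that would produce the same expected posterior covariance. Replacing $K$ by $K+h$ amounts to adding a side observation $\sqrt h\,\theta+z'$.

### 2.3. Spectral Potential

For $p=1$, write $i(\gamma)$, $\operatorname{mmse}(\gamma)$ and $\alpha(\gamma)$ for $I$, $C$ and $A$. Given a probability measure $\mu$ on $[0,L]$, define
$$
\Psi(\gamma)=i(\gamma)+\int\log\frac{\lambda+\alpha(\gamma)}{\gamma+\alpha(\gamma)}\,\mu(d\lambda).
$$
The function $\alpha$ is non-decreasing by Lemma 8, and
$$
d\Psi=\Big\{\int\frac{\mu(d\lambda)}{\lambda+\alpha}-\frac1{\gamma+\alpha}\Big\}\,d\alpha .
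$$
The bracket is non-positive at $0$ and non-negative on $[L,\infty)$. Hence $\Psi$ attains its minimum at some $\gamma\in[0,L]$ solving
$$
\operatorname{mmse}(\gamma)=\frac1{\gamma+a}=\int\frac{\mu(d\lambda)}{\lambda+a},\qquad a=\alpha(\gamma).\tag{2}
$$
These are the replica fixed-point equations, and $\min\Psi$ is the replica prediction.

## 3. Theoretical Guarantee

### 3.1. Condition on Design

**Assumption 2.** We have $\|J\|\le L$ and, for every integer $r\ge1$,
$$
\frac1p\sum_{j=1}^p\max_l\Big|(J^r)_{jl}-\delta_{jl}\int\lambda^r\mu(d\lambda)\Big|\longrightarrow0\qquad(p\to\infty).
$$

**Example 1** (Tight frames). Suppose that the columns of $X$ have squared norm $s$, that $XX^*=sp/n$, and that $n/p\to\beta\in(0,1)$. Then $J^r=(sp/n)^{r-1}J$. If the largest inner product between distinct columns tends to zero, Assumption 2 holds with $\mu=(1-\beta)\delta_0+\beta\delta_{s/\beta}$. One instance is $X=\sqrt s\,[I_n,F_n]$, with $F_n$ the unitary Fourier matrix.

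**Example 2** (Semi-random designs). The universality class of [DSL24] requires the entries in Assumption 2 to be $O(p^{-1/2+\epsilon})$, together with random column signs. We need neither the rate nor the signs.

Some such condition is needed, because a diagonal $J$ gives $I(J)\to\int i\,d\mu$.

### 3.2. Exact Information and Risk

**Theorem 1.** *Under Assumptions 1 and 2,*
$$
\lim_{p\to\infty}\frac1p I(\theta;y)=\min_{\gamma\ge0}\Psi(\gamma).
$$

There is no restriction on the noise level or on the number of solutions of (2). In particular, first-order phase transitions occur at the same locations for all designs with the same $\mu$.

**Theorem 2.** *Suppose also that $\alpha$ takes a single value $a_*$ on the minimizers of $\Psi$. Then*
$$
\frac1pE|X(\theta-\hat\theta)|^2\to\int\frac{\lambda\,\mu(d\lambda)}{\lambda+a_*},\qquad 
\lim_{h\downarrow0}\limsup_{p\to\infty}\big\|C(J+h)-(J+a_*)^{-1}\big\|_2=0 .
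$$
*If $\mu\neq\delta_0$, the additional hypothesis holds for the design $\sqrt s\,X$ for all but countably many $s>0$.*

Thus no estimator has asymptotic risk per coordinate below $\int(\lambda+a_*)^{-1}d\mu$. The posterior mean attains this value given vanishingly weak side information.

## 4. Approximation for Posterior Distribution

This section does not use Assumption 2. Fix a regular prior and constants $0<c<L$. For $c\preceq K\preceq L$, let
$$
y_t=\sqrt t\,K^{1/2}\theta+z,\qquad \hat\theta_t=E[\theta\mid y_t],\qquad C_t=C(tK),\qquad A_t=A(tK).
$$
An over-parameterized design is covered by taking $K=J+c$ with $c$ arbitrarily small.

**Theorem 3.** *For every $\varepsilon>0$ there is $k=k(\varepsilon,\pi,c,L)$ with the following property. Let $p$, $K$ and a unit vector $v\in\mathbb C^p$ be arbitrary. For all $t\in[1,2]$ outside a set of measure at most $\varepsilon$, there is a deterministic $k$-sparse vector $b$ such that, with $w=v-b$,*
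$$
E\,d_{BL}\Big(\operatorname{Law}(v^*\theta\mid y_t),\ \operatorname{Law}(b^*\theta\mid y_t)*CN(w^*\hat\theta_t,\;w^*C_tw)\Big)\le\varepsilon,
\qquad |b^*C_tw|\le\varepsilon .
$$

The Gaussian factor has non-random variance, and $k$ does not depend on the dimension. The second inequality gives $b^*C_tb\le\varepsilon+\sqrt k\,|b|\,\|C_tv\|_\infty$. So the posterior of $v^*\theta$ is itself nearly Gaussian when no single coefficient has appreciable expected posterior covariance with it.

**Theorem 4.** *In the same setting, $k$ can be chosen so that the following also holds. For each $j$, and all $t\in[1,2]$ outside a set of measure at most $\varepsilon$, the column $A_t\mathbf e_j$ is within Euclidean distance $\varepsilon$ of a $k$-sparse vector.*

## 5. Proof Overview and Discussion

### 5.1. Gaussian Approximation

At almost every noise level, posterior expectations are stable under small perturbations of $(\theta,z)$. In the limit they become functions of countably many individual coefficients and countably many Gaussian variables, which are limits of polynomials. The information carried by the data is invariant under shifts of these Gaussians.

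Shift invariance alone would allow the data to reveal a Gaussian variable modulo a lattice. Rotation invariance excludes this, and the information relevant to $v^*\theta$ turns out to be linear. Appendix A gives the proof.

### 5.2. Spectral Formula

Theorem 1 follows from two bounds, both under Assumptions 1 and 2.

**Proposition 1.** *Let $a>0$ and $e=\int(\lambda+a)^{-1}d\mu$. For every bounded sequence $K=K_p\succeq0$,*
$$
I(K)\le\sup_{\gamma\ge0}\{i(\gamma)-e\gamma\}+\log e+\operatorname{ld}(J+a)+\tau\big((J+a)^{-1}K\big)+o(1).\tag{3}
$$

**Proof Outline of Proposition 1.** We take the Legendre transform of $I$ and move its argument from $e$ to $(J+a)^{-1}$. After averaging over weak side information, the effective precisions involved are totally ordered. This ordering bounds the derivative along the path by the inner product of $(J+a)^{-1}-e$ with a nearly sparse matrix, which vanishes in the limit.

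**Proposition 2.** $\liminf_p I(J)\ge\min\Psi$.

**Proof Outline of Proposition 2.** We disconnect $\theta$ from the design one small subspace at a time. On that subspace, the design receives a Gaussian signal and $\theta$ receives a scalar Gaussian channel. Theorem 4 lets us choose the subspace so that, to first order, a suitable potential does not increase. The Golden–Thompson inequality bounds the final value from below.

### 5.3. Connection to Ridge Estimators

Theorem 2 says that the error covariance of the nonlinear Bayes estimator equals that of ridge regression in a Gaussian model with prior precision $a_*$. The prior enters only through this number, and $a_*\ge1/\rho$. Spectral analyses of Gaussian priors, such as [WI23], therefore have an exact counterpart for non-Gaussian priors.

## 6. Conclusion

For delocalized designs, the spectrum determines the mutual information at all noise levels. For general designs, the non-Gaussianity of a linear functional's posterior is carried by a bounded number of coordinates.

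The results have three limitations. Circular symmetry is essential to Lemma 4, so real-valued priors are not covered. The coefficients are drawn from the prior, unlike the fixed parameter of [WI23]. Finally, the proofs use compactness and give no rates.

## Appendix A. Proofs of Theorems 3 and 4

Suppose that either theorem fails for some $\varepsilon$. Take counterexamples $(p,K,v,j_0)$ for $k=1,2,\dots$, and take all limits along a non-principal ultrafilter. Write $X=K^{1/2}$ and $\theta_j=f(\xi_j)$. The underlying randomness $(\xi,z)$ is regarded as a real Gaussian vector.

We work on the ultraproduct (Loeb) probability space. Its square-integrable variables are the limits of uniformly square-integrable sequences, and $Q_t=E[\,\cdot\mid y_t]$ induces a conditional expectation on it. Let $P_r$ be the Ornstein–Uhlenbeck operator that averages over $z\mapsto rz+\sqrt{1-r^2}\,z'$. Rotations $(\xi,z)\mapsto e^{\mathrm i\phi}(\xi,z)$ commute with $Q_t$ and $P_r$.

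A *site* is a sequence of indices modulo the ultrafilter. In the ultraproduct of the spaces $\mathbb C^p$, a vector is *localized* if it lies in the closed span of the $\mathbf e_j$ over all sites $j$. It is *diffuse* if it is orthogonal to that span.

### A.1. Gaussian Generators

Let $\mathcal H$ be the closed span of the limits of $L^2$-bounded sequences $I_d(T)$ of Wiener integrals of fixed order. By hypercontractivity, all moments of such sequences pass to the limit. Call $I_d(T)$, $d\ge1$, *primitive* if, for each $0<l<d$, the operator norm of $T$ as a map from $l$-tensors to $(d-l)$-tensors tends to zero.

**Lemma 1.** *Primitive variables are jointly Gaussian, and $\mathcal H$ is the $L^2$ space of the $\sigma$-field they generate. Wick products of orthonormal primitives are the corresponding Hermite polynomials. If $g=I_d(T)$ is primitive with unit variance, then $D_T=\langle T,\nabla^d\rangle$ acts on each chaos as $\partial/\partial g$.*

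*Proof.* A chaos of order $d$ is primitive exactly when it is orthogonal to all Wick products of two chaoses of smaller order. By induction on $d$, Wick products of primitives span a dense subspace of $\mathcal H$.

A contraction of a primitive tensor with a bounded tensor, over a proper non-empty subset of the former's indices, tends to zero. The product formula [Jan97] therefore gives $g\Phi=g\diamond\Phi+D_T\Phi$ for every chaos $\Phi$. For the same reason, for primitives $g_1,\dots,g_m$,
$$
D_T(g_1\diamond\dots\diamond g_m)=\sum_lE[gg_l]\mathop{\diamond}_{l'\ne l}g_{l'} .
$$
These are the Gaussian Hermite recursions. Since non-empty Wick products have mean zero, they determine all joint moments. ∎

Choose an orthonormal basis of the closed span of the primitives that contains the normalized real and imaginary parts of every $\xi_j$. Call its other members *diffuse*. They can be chosen with definite total order $d$ and definite order in $z$. They can also be chosen so that rotations either fix them or turn them in pairs at an integer frequency at most $d$.

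Let $T_{(j)}$ be the part of $T$ with an index belonging to $\xi_j$. Every diffuse member satisfies
$$
\max_j\|T_{(j)}\|_{HS}\to0.\tag{A.1}
$$
For $d\geq2$ this follows from primitivity, and for $d=1$ from orthogonality to the $\xi_j$.

If $w$ is a diffuse vector, the Hermite expansion of $f$ shows that $w^*\theta$ lies in the closed complex span of the diffuse members of frequency one.

**Lemma 2.** *Let $\Phi$ be an $L^2$-bounded sequence of functions of $y_t$, and let $\frac12\le r<1$. Then $P_r\Phi$ is a function of $y_{t/r^2}$ whose derivative tensors of each order are bounded in $L^2$. In particular, its limit lies in $\mathcal H$. Moreover,*
$$
E|\nabla_{\xi,z}P_r\Phi|^2\lesssim\frac{\|\Phi\|^2-\|P_r\Phi\|^2}{1-r^2}.
$$
*If $T$ is bounded and satisfies (A.1), then $(1-Q_{t/r^4})P_rD_TP_r\Phi\to0$ in $L^2$.*

*Proof.* Put $u=t/r^2$. By definition, $P_r\Phi=G(y_u)$ for a smooth $G$. Hermite expansion in $z$ bounds its $z$-derivatives. In the first-order bound we use $mr^{2m}\le(1-r^{2m})/(1-r^2)$. The chain rule transfers these bounds to $\xi$, because $X$ and all derivatives of $f$ are bounded.

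The chain rule also writes $D_TG(y_u)$ as a bounded number of terms
$$
S=\sum_{\mathbf j=(j_1,\dots,j_l)}w_{\mathbf j}(y_u)\prod_{\nu=1}^lf_\nu(\theta_{j_\nu}).
$$
Each $f_\nu$ is a derivative of $f$ composed with $f^{-1}$, so it is continuous and constant outside a compact set. Each $w_{\mathbf j}$ is the inner product, over the $z$-indices, of a slice of $T$ with a slice of a tensor $H(y_u)$, where $E\|H\|_{HS}^2=O(1)$. By Cauchy–Schwarz,
$$
\sum_{\mathbf j}|w_{\mathbf j}|\le\|T\|_{HS}\|H\|_{HS},\qquad
\sum_j\Big(\sum_{\mathbf j\ni j}|w_{\mathbf j}|\Big)^2\le d\max_j\|T_{(j)}\|_{HS}^2\,\|H\|_{HS}^2 .
$$

Take a fresh observation $y'=\sqrt\delta X\theta+z'$, where $u+\delta=u/r^2$. Since $K\succeq c$, adding independent noise to $X^{-1}y'/\sqrt\delta$ produces $\theta+\zeta$, with $\zeta$ an i.i.d. Gaussian vector of fixed variance.

In each product in $S$, group the factors by site. Each resulting one-site function is a constant plus a uniform limit of functions with smooth, compactly supported Fourier transform. Each such approximation has the form $x\mapsto E\psi(x+\zeta_1)$ with $\psi$ bounded. Substitute $\psi(\theta_j+\zeta_j)$ for the one-site factors, and call the result $\hat S$.

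Conditionally on $(\xi,z)$, the first bound makes the bias of $\hat S$ arbitrarily small in $L^2$. The second bound, (A.1) and the Efron–Stein inequality make its variance tend to zero.

Finally, put $z''=rz+\sqrt{1-r^2}\,z'$. The pair $(y_u,y')$ is equivalent to $\sqrt{u+\delta}\,X\theta+z''$ together with noise independent of $(\xi,z'')$. So $E[\hat S\mid\xi,z'']$ is a function of that single observation. Since $E[S\mid\xi,z'']=(P_rS)(\xi,z'')$, Jensen's inequality finishes the proof. ∎

### A.2. Regular Noise Levels

Choose a countable set $R\ni j_0$ of sites, a countable family $g=(g_k)$ of diffuse basis members closed under pairing, and a separable closed space $\mathcal V$ of vectors. Put $\mathcal H_0=L^2(\sigma(g,\xi_R))$. For finitely supported real $a$, let $\varphi_a=\exp\langle a,(g,\xi_R)\rangle$. We require the following.

- $\mathcal V$ contains $v$ and the $\mathbf e_j$, $j\in R$. It is invariant under $X^{\pm1}$ and under $C_u$ for rational $u>0$. The localized parts of its elements are supported on $R$.
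- $w^*\theta$ and $w^*z$ belong to $\mathcal H_0$ for all $w\in\mathcal V$.
- $P_rQ_u\varphi_a\in\mathcal H_0$ for rational $a$, $u$ and $r\in[\frac12,1)$.

Each requirement adds countably many generators, so countably many rounds of enlargement satisfy all three.

Write $d_k$ for the order of $g_k$, $\nabla=(\partial_k)$ for the gradient in $g$, and $\|w\|_*^2=\sum d_kw_k^2$. If $F_d$ is the component of $F\in\mathcal H_0$ of order $d$, Lemma 1 gives the *energy*
$$
\sum_dd\,\|F_d\|^2=E\|\nabla F\|_*^2+E\sum_{j\in R}|\nabla_{\xi_j}F|^2 .
$$

Let $\varphi=\varphi_a$ and $N(t)=\|Q_t\varphi\|^2$. For $1\le t<t'\le2$ put $r=\sqrt{t/t'}$. The function $P_rQ_t\varphi$ is fixed by $Q_{t'}$, and $\|P_r\varphi-\varphi\|=O(1-r)$. Expanding the square gives
$$
\|Q_{t'}\varphi-P_rQ_t\varphi\|^2+\big(\|Q_t\varphi\|^2-\|P_rQ_t\varphi\|^2\big)\le N(t')-N(t)+c_a(t'-t).\tag{A.2}
$$
Thus $N(t)+c_at$ is non-decreasing. Call $t\in(1,2)$ *good* if $N$ is differentiable at $t$ for every rational $a$. Almost every $t$ is good.

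Fix a good $t$ and write $Q=Q_t$. Let $\mathcal G$ be the $\sigma$-field generated by the variables $F_a=Q\varphi_a$ with $a$ rational. Let $x_j(\delta)\in\ell^2$ be the shift of $g$ caused by $z\mapsto z+\delta\sqrt tX\mathbf e_j$. It moves only first-order members of $g$, and the map $(\delta_j)\mapsto\sum_jx_j(\delta_j)$ is bounded on $\ell^2$.

**Lemma 3.** *On $\mathcal H_0$, the map $u\mapsto Q_u$ is strongly continuous at $t$, and $Q=E[\,\cdot\mid\mathcal G]$. For rational $a$:*

1. *$F_a$ has finite energy.*
2. *$F_a$ is invariant under $(\theta_j,g)\mapsto(\theta_j+\delta,\;g-x_j(\delta))$ for $j\in R$.*
3. *$\partial_kF_a=a_kF_a-\operatorname{Cov}(\varphi_a,g_k\mid\mathcal G)$.*

*Proof.* Since $(1-P_r)^2\preceq1-P_r^2$, inequality (A.2) gives continuity of $Q_u\varphi_a$ at $t$. These exponentials are total in $\mathcal H_0$, so strong continuity follows. Letting rational $u\uparrow t$ in (A.2) shows that $F_a\in\mathcal H_0$; here we use that every $P_r$ preserves $\mathcal H_0$. Hence $Q=E[\,\cdot\mid\mathcal G]$ on $\mathcal H_0$.

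By (A.2) and Lemma 2, the energy of $P_rF_a$ stays bounded as $r\uparrow1$. This proves (1). Apply the chain rule to $P_rF_a$ and let $r\uparrow1$. The derivative of $F_a$ in $\theta_j$, in direction $\delta$, is then $\langle\nabla F_a,x_j(\delta)\rangle$. This proves (2).

By Lemmas 1 and 2, $P_r\partial_kP_rF_a$ is fixed by $Q_{t/r^4}$. It converges to $\partial_kF_a$ as $r\uparrow1$, so strong continuity shows that $\partial_kF_a$ is $\mathcal G$-measurable. Integrating by parts twice gives
$$
E[F_b\,\partial_kF_a]=E[F_aF_b\,Qg_k]-E[\varphi_a\partial_kF_b]=E\big[F_b\{F_aQg_k-(g_k-a_k)\varphi_a\}\big].
$$
The $F_b$ are total in $L^2(\mathcal G)$, which proves (3). ∎

### A.3. Linearity of the Information

**Lemma 4.** *For each $w\in\mathcal V$ there is a localized vector $b$, supported on $R$, such that*
$$
w^*\theta=Z+b^*\theta+\zeta .
$$
*Here $Z$ is $\mathcal G$-measurable, and $\zeta$ is a centred circular Gaussian independent of $\mathcal G\vee\sigma(\xi_R)$.*

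*Proof.* Let $W$ be the $\|\cdot\|_*$-closed span of the vectors $\nabla F_a$, with $a$ rational. This is a $\mathcal G$-measurable random subspace.

**Step (i): $W$ is deterministic.** Lemma 3(3) extends to real $a$ by $L^2$ continuity. For $\psi_a=\log Q\varphi_a$ it reads
$$
\partial_k\psi_a+\frac{\partial\psi_a}{\partial a_k}=a_k+Qg_k .
$$
All terms are integrable, since $1/Q\varphi_a\le Q\varphi_{-a}$. Let $1_k$ be the $k$-th unit vector. Then $(\partial_s+\partial_k)(\psi_{a+s1_k}-\psi_{s1_k})=a_k$, and integration yields
$$
\psi_a(g+s1_k)=a_ks+\psi_{a-s1_k}(g)-\psi_{-s1_k}(g).
$$
Differentiating shows that $W$ is invariant under rational shifts of each $g_k$. So $W$ is a function of $\xi_R$ alone. By Lemma 3(2), it is then invariant under shifts of each $\theta_j$. Kolmogorov's zero–one law, applied to the distances from $W$ to a countable dense set, shows that $W$ is constant.

Rotations with rational sine and cosine permute the $F_a$. They are dense among all rotations, so $W$ is rotation invariant.

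**Step (ii): A covariance identity.** Let $\mathsf L$ be the generator of rotations, and let $\Lambda$ be its action on the coordinates $g$. Let $\mathsf L_m$ rotate only the first $m$ pairs and the first $m$ sites. For $F=F_b$, Lemma 3(2) gives
$$
\mathsf L_mF=\sum_k(\Lambda g)_k\partial_kF+\sum_j\langle\nabla F,x_j(\mathrm i\theta_j)\rangle,
$$
with both sums restricted accordingly. For $\varphi=\varphi_a$ define
$$
\ell_\varphi(q)=\sum_k\operatorname{Cov}(\varphi,(\Lambda g)_k\mid\mathcal G)\,q_k+\sum_{j\in R}\big\langle q,\,x_j(\mathrm i\operatorname{Cov}(\varphi,\theta_j\mid\mathcal G))\big\rangle .
$$
By Lemma 3, the vector $\operatorname{Cov}(\varphi,g\mid\mathcal G)$ has square-integrable $\|\cdot\|_*$-norm. Since $\theta_j+t^{-1/2}(X^{-1}z)_j$ is observed, that norm also controls $\sum_j|\operatorname{Cov}(\varphi,\theta_j\mid\mathcal G)|^2$. Frequencies are at most orders. Hence $\ell_\varphi$ is $\|\cdot\|_*$-continuous, with square-integrable norm.

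Let $G=\chi(F_{2a},F_{a_1},\dots,F_{a_l})$ with $\chi\in C_c^\infty$, and put $Y=(\varphi-Q\varphi)G$. Then $Y$ has finite energy. Indeed, $\nabla G$ is $\mathcal G$-measurable, it controls the $\xi$-gradient of $G$, and it vanishes outside a set on which $Q\varphi^2=F_{2a}$ is bounded.

In the complex Hermite basis, $\mathsf L_m$ is diagonal, with eigenvalues bounded in modulus by the order. Dominated convergence gives $E[Y\mathsf L_mF]\to E[Y\mathsf LF]$. The limit is zero, because $\mathsf LF=Q\mathsf L\varphi_b$ is $\mathcal G$-measurable. Conditioning on $\mathcal G$ first shows that the same limit equals $E[G\,\ell_\varphi(\nabla F)]$.

As $G$ is arbitrary, $\ell_\varphi(\nabla F)=0$. Thus $\ell_\varphi$ vanishes on $W$ almost surely.

**Step (iii): Decomposition.** Let $W_1$ be the $\ell^2$-closure of the frequency-one part of $W$, and put
$$
\tilde g(q)=\langle g,q\rangle+\sum_{j\in R}\langle q,x_j(\theta_j)\rangle .
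$$
For $q\in W$ of frequency one, Step (ii) says that $\operatorname{Cov}(\varphi_a,\mathsf L\tilde g(q)\mid\mathcal G)=0$ for all rational $a$. So $\mathsf L\tilde g(q)$ is $\mathcal G$-measurable. It is the rotation of $\tilde g(q)$ through a right angle, so $\tilde g(q)$ is also $\mathcal G$-measurable. This extends to $q\in W_1$ by continuity.

Now let $q$ have frequency one and be orthogonal to $W_1$. By rotation invariance, $q$ is orthogonal to $W$, so every $F_a$ is constant in direction $q$. The variables $\langle g,q\rangle$ for such $q$ are therefore jointly independent of $\mathcal G\vee\sigma(\xi_R)$.

The diffuse part of $w$ contributes to $w^*\theta$ a linear form in $g$ of frequency one. Splitting it along $W_1$ and its orthogonal complement gives the decomposition. The splitting commutes with rotations. Hence the term in $\theta_R$ is complex-linear and $\zeta$ is circular. ∎

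### A.4. Completion of the Proofs

We have $w^*C_uw=\|w^*\theta\|^2-\|Q_uw^*\theta\|^2$, and $C_u$ is monotone in $u$. So Lemma 3 makes $C_u$ strongly continuous on $\mathcal V$ at $t$. It follows that $\mathcal V$ is invariant under $C_t$, $C_t^{-1}$ and $A_t$, and that $A_u\mathbf e_{j_0}$ is continuous at $t$.

In Lemma 4, necessarily $\zeta=(w-b)^*(\theta-\hat\theta_t)$. This variable is independent of $\theta_j$ for $j\in R$. By Lemma 8(b),
$$
\big(C_t(w-b)\big)_j=\big(A_tC_t(w-b)\big)_j=0\qquad(j\in R).\tag{A.3}
$$
Taking $w=v$ gives both assertions of Theorem 3 in the limit, with zero error and localized $b$.

Next let $d$ be the diffuse part of $A_t\mathbf e_{j_0}$, and take $w=C_t^{-1}d$. Then (A.3) gives $b^*C_tb=b^*d=0$, so $b=0$. The second identity in (A.3) now gives $|d|^2=\mathbf e_{j_0}^*A_td=0$. Thus $A_t\mathbf e_{j_0}$ is localized.

Truncate these localized vectors to finitely many sites. For ultrafilter-most indices, both theorems then hold at $t$ with error $\varepsilon/2$ and bounded sparsity.

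With the same sparse vectors, they hold with error $\varepsilon$ on an interval around $t$. To see this, couple the observations $y_u$ so that posterior expectations of functions $\chi(\theta)$ are martingales in $u$. Their squared $L^2$ increments within an interval are bounded by the increment of $\|Q_u\chi\|^2$ between its endpoints. This is small by Lemma 3. By tightness, finitely many $\chi$ control the distances $d_{BL}$ up to a small error. Monotonicity likewise controls $C_u$ and $A_u\mathbf e_{j_0}$ through the endpoints.

Finitely many such intervals cover a compact set of good points of measure greater than $1-\varepsilon$. This contradicts the choice of counterexamples. ∎

## Appendix B. Proofs of Propositions 1 and 2

By Lemma 8(e), we may assume that the prior is regular. Indeed, under $W_2$-approximation $i$ converges locally uniformly, and so do $\operatorname{mmse}$ and $\Psi$ by concavity. Also, the supremum in (3) can be restricted to $\gamma\le1/e$.

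### B.1. Preparation

It suffices to prove both propositions along an arbitrary non-principal ultrafilter. Let $\mathcal M$ be the tracial ultraproduct of the matrix algebras: bounded sequences modulo those with $\|\cdot\|_2\to0$. The function $I$ is Lipschitz in $\|\cdot\|_2$, so it is defined on the positive cone of $\mathcal M$.

Let $\mathcal L$ be the von Neumann subalgebra generated by bounded sequences having a bounded number of non-zero entries in each row and column. For a subalgebra $\mathcal N$, let $E_{\mathcal N}$ be the trace-preserving conditional expectation. Say that $\mathcal N$ is *independent of $J$* if $E_{\mathcal N}J^r=\tau(J^r)$ for all $r$. Assumption 2 implies that $\mathcal L$ is independent of $J$.

**Lemma 5.** *For $K=[K_p]\succeq0$, the monotone limit $\hat A(K)=\lim_{h\downarrow0}[A(K_p+h)]$ does not depend on the representative and lies in $\mathcal L$. Lemma 8(c) holds in $\mathcal M$ with $\hat A$ in place of $A$. If bounded $K_n\succeq K$ converge to $K$ in $\|\cdot\|_2$, then $\hat A(K_n)\to\hat A(K)$ in $\|\cdot\|_2$.*

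*Proof.* Put $\hat C(K)=(K+\hat A(K))^{-1}$. By concavity,
$$
\tau(\hat C(K))=\sup_{h>0}\frac{I(K+h)-I(K)}h .
$$
Two representatives have the common upper representative $K_p+|K_p'-K_p|$. The resulting operators $\hat C$ are ordered and have equal traces, so they coincide.

Lemma 8(c) passes to the limit. The displayed trace is lower semicontinuous in $K$, and $\hat C(K_n)\preceq\hat C(K)$. This proves the last assertion.

Fix $0<\varepsilon<h<1$, and average Theorem 4 over $j$. There is $t_p\in[1,1+h]$ such that all but a fraction $\varepsilon/h$ of the columns of $A(t_p(K_p+h))$ are $\varepsilon$-close to $k$-sparse vectors. Delete the entries of modulus below $\varepsilon/\sqrt k$. This leaves an element of $\mathcal L$ and costs $O(\sqrt{\varepsilon/h})$ in $\|\cdot\|_2$. The original matrix lies between $A(K_p+h)$ and $A(K_p+O(h))$. Letting $\varepsilon\to0$ and then $h\to0$ gives $\hat A(K)\in\mathcal L$. ∎

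### B.2. Upper Bound

**Lemma 6.** *Let $\nu$ be a probability measure on a bounded, totally ordered family of matrices $B\succeq0$, with an atom at $0$. For each $D\succ0$ there is a unique $K(D)\succ0$ such that $\int(K(D)+B)^{-1}d\nu=D$. The map $H(D)=D^{-1}-K(D)$ satisfies*
$$
\tau\big((H(D)-H(D'))(D-D')\big)\le0 .
$$

*Proof.* The matrix $K(D)$ is the unique maximizer of $\int\operatorname{ld}(K+B)\,d\nu-\tau(DK)$. The atom keeps the maximizer in the interior.

Put $D_B=(K(D)+B)^{-1}$. On Hermitian matrices define $\mathcal K(Y)=\int D_BYD_B\,d\nu$ and $\mathcal K_0(Y)=DYD$. Then
$$
\tau\big(Y(\mathcal K-\mathcal K_0)(Y)\big)=\tfrac12\iint\tau\big(Y(D_B-D_{B'})Y(D_B-D_{B'})\big)\,d\nu\,d\nu\ge0,
$$
because each $D_B-D_{B'}$ is semidefinite. The derivative of $H$ is $\mathcal K^{-1}-\mathcal K_0^{-1}$, which is therefore non-positive. Integrate along the segment from $D'$ to $D$. ∎

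*Proof of Proposition 1.* Fix $w\in(0,1)$. At finite $p$, define
$$
U(K)=w\operatorname{ld}K+\frac{1-w}w\int_0^wI(K+h)\,dh,\qquad U^*(D)=\max_{K\succ0}\{U(K)-\tau(DK)\}.
$$
Put $T=(J+a)^{-1}-e$ and $D_s=e+sT$ for $s\in[0,1]$. Let $K_s$ be the maximizer for $D_s$.

The first-order condition is $\int(K_s+B)^{-1}d\nu=D_s$. Here $\nu$ has mass $w$ at $0$, and its remaining mass is spread uniformly over
$$
B_h=h+A(K_s+h),\qquad0<h<w .
$$
This family is totally ordered by Lemma 8(b). Also $wD_s^{-1}\preceq K_s\preceq D_s^{-1}$.

Let $\Xi(s)=U^*(D_s)+\operatorname{ld}D_s$. For $s>0$, apply Lemma 6 to this $\nu$, with $D=D_s$ and $D'=e$:
$$
\Xi'(s)=\tau\big((D_s^{-1}-K_s)T\big)\le\tau\big((e^{-1}-\Gamma_s)T\big).
$$
Here $\Gamma_s$ maximizes $\int\operatorname{ld}(\Gamma+B)\,d\nu-e\tau(\Gamma)$, and $w/e\preceq\Gamma_s\preceq1/e$.

Take any sequence $s_p\in(0,1]$ and pass to $\mathcal M$. Integration in $h$ commutes with the limit by monotonicity. By Lemma 5, $B_h\in\mathcal L$ at every continuity point of $h\mapsto\tau(B_h)$, hence for almost every $h$.

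Strong concavity gives $\operatorname{ld}E_{\mathcal L}Y\ge\operatorname{ld}Y$ for invertible $Y\succ0$, with equality only if $Y\in\mathcal L$. So the maximizer $[\Gamma_{s_p}]$ equals its conditional expectation onto $\mathcal L$. Since $E_{\mathcal L}T=0$, we get $\lim_p\sup_s\Xi'(s)\le0$. Therefore $\Xi(1)\le\Xi(0)+o(1)$, and
$$
U(K+w)\le U^*(e)+\log e+\operatorname{ld}(J+a)+\tau\big((J+a)^{-1}(K+w)\big)+o(1).
$$

The left side is at least $w\log w+(1-w)I(K)$. By Lemma 8(d), $U^*(e)\le\sup_\gamma\{i(\gamma)-e\gamma\}+O(w)$. Let $w\to0$. ∎

### B.3. Lower Bound

Call a subalgebra *admissible* if it is independent of $J$ and is generated by $\mathcal L$ and countably many further elements. For a projection $P\neq0$, write $\tau_P(Y)=\tau(PYP)/\tau(P)$.

**Lemma 7.** *Let $\mathcal N$ be admissible, let $P\in\mathcal N$ be a non-zero projection, and let $\mathcal B$ be generated by $\mathcal N$ and $J$. There is an admissible $\mathcal N'\supset\mathcal N$ that contains, for each $\varepsilon\in(0,1)$, a projection $P'\le P$ with $\tau_P(P')=\varepsilon$ and*
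$$
\tau_{P'}\big(|P'YP'-\tau_P(Y)P'|^2\big)\le\varepsilon\|Y\|^2\qquad\text{for all }Y\in\mathcal B.\tag{B.1}
$$

*Proof.* Let $S_p$ be a normalized GUE matrix. For bounded deterministic $Y_1,\dots,Y_l$, the expectation of $\tau(S_pY_1\cdots S_pY_l)$ equals the sum over non-crossing pairings up to $o(1)$, uniformly in the $Y_i$. On the event $\|S_p\|\le3$, whose probability tends to one, deviations of fixed size have probability at most $e^{-c'p^2}$ [Voi91, AGZ10].

Bounded matrices with at most $k$ entries per row and column have nets of size $e^{O(p\log p)}$. A union bound and a diagonal choice of realizations give a semicircular $S\in\mathcal M$ satisfying the pairing formula on a $*$-algebra that generates $\mathcal B$. By Kaplansky density, the formula holds on $\mathcal B$.

The formula shows that $E_{\mathcal B}$ maps words in $S$ and $\mathcal N$ into $\mathcal N$. So the algebra $\mathcal N'$ they generate is admissible. It also shows that $PSP$ is semicircular and free from $P\mathcal BP$ under $\tau_P$.

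Let $P'\le P$ be a spectral projection of $PSP$ with $\tau_P(P')=\varepsilon$. For centred $Y\in P\mathcal BP$, freeness gives $\tau_P(P'Y^*P'Y)=\varepsilon^2\tau_P(Y^*Y)$. This is (B.1). ∎

*Proof of Proposition 2.*

**Step (i): Partial disconnection.** Consider triples $(\mathcal N,Q,\Gamma)$ in which $\mathcal N$ is admissible, $Q\in\mathcal N$ is a projection, and $\Gamma\in Q^\perp\mathcal NQ^\perp$ satisfies $0\preceq\Gamma\preceq L$. Define
$$
B=Q^\perp(J+\alpha(\Gamma))Q^\perp+Q,\qquad K=QJQ-QJQ^\perp B^{-1}Q^\perp JQ+\Gamma,
$$
$$
F=I(K)+\operatorname{ld}B-\tau\big(Q^\perp\log(\Gamma+\alpha(\Gamma))\big).
$$
The $Q$-block of $K$ is a Schur complement, so $0\preceq K\preceq L$. For $Q=1$ we have $F=I(J)$.

Fix $\eta>0$, and keep the triples with $F\le I(J)+\eta\,\tau(Q^\perp)$. Say that a primed triple extends another if $Q'<Q$, $\Gamma'Q^\perp=\Gamma$ and $\mathcal N'\supset\mathcal N$.

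Every chain has a countable cofinal subset, because $\tau(Q)$ strictly decreases. Along it, $Q$ and $\Gamma$ converge in $\|\cdot\|_2$, and $F$ converges with them. The algebra generated by the corresponding $\mathcal N$ is admissible. Zorn's lemma thus gives a maximal triple. We show that it has $Q=0$.

**Step (ii): Choice of a subspace.** Suppose $Q\ne0$. Put
$$
A=\hat A(K),\qquad C=(K+A)^{-1},\qquad \Theta=(E_{\mathcal N}C)^{-1}-A .
$$
By Lemma 5, $A\in\mathcal N$. Hence $(L+A)^{-1}\preceq E_{\mathcal N}C\preceq A^{-1}$, and $0\preceq\Theta\preceq L$. From $K-\Theta=C^{-1}-(E_{\mathcal N}C)^{-1}$ we obtain
$$
E_{\mathcal N}[C(K-\Theta)]=0,\qquad E_{\mathcal N}[(K-\Theta)C(K-\Theta)]=E_{\mathcal N}[K-\Theta].\tag{B.2}
$$
Since $KQ^\perp=\Gamma$, the first identity gives $\Theta Q^\perp=\Gamma$. So $\Theta$ commutes with $Q$.

Given $\delta>0$, choose $\gamma\in[0,L]$ and a non-zero spectral projection $P\le Q$ of $\Theta$ restricted to $Q$, such that $\|(\Theta-\gamma)P\|\le\delta$. Take $\mathcal N'$ and $P'$ from Lemma 7, and set
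$$
Q'=Q-P',\qquad\Gamma'=\Gamma+\gamma P'.
$$

**Step (iii): Change of the potential.** Put $s=\gamma+\alpha(\gamma)$ and $v=P'(K-\gamma)P'$. Let $V$ be the row $(P',\,(K-\gamma)P')$. The quotient rule for Schur complements gives
$$
\operatorname{ld}B'-\operatorname{ld}B=\tau\big(P'\log(s+v)\big),\qquad K'=K+VMV^*,\qquad
M=-\frac1{s+v}\begin{pmatrix}-sv&s\\s&1\end{pmatrix}.
$$
The entries of $M$ lie in $P'\mathcal MP'$. They are uniformly bounded, because $s+v\succeq1/\rho$.

Let $\varepsilon\to0$. By (B.1), in the normalized $2$-norm of this corner, $v$ tends to the scalar $v_0=\tau_P(K-\gamma)$. Likewise, $M$ and $V^*CV$ tend to scalar matrices $M_0$ and $G$. By (B.2),
$$
G=\operatorname{diag}\big(\tau_P(C),\,v_0\big)+O(\delta).
$$
A direct calculation, in which $\tau_P(C)$ cancels, gives
$$
\det(1+GM_0)=\frac s{s+v_0}+O(\delta).\tag{B.3}
$$

Choose a constant $\kappa\ge\|M\|$, and put $K_+=K+\kappa VV^*$ and $A_+=\hat A(K_+)$. Then $K_+$ dominates both $K$ and $K'$. By Lemma 5, $A_+\in\mathcal L$ and $A_+\to A$. Since (B.1) is uniform over $\mathcal B$, the matrix $V^*(K+A_+)^{-1}V$ also tends to $G$.

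Apply Lemma 8(c) from $K$ to $K_+$, and then from $K_+$ to $K'$:
$$
\begin{aligned}
I(K')-I(K)\le{}&\big[\operatorname{ld}(K_++A)-\operatorname{ld}(K+A)\big]-\big[\operatorname{ld}(K_++A_+)-\operatorname{ld}(K+A_+)\big]\\
&+\big[\operatorname{ld}(K'+A_+)-\operatorname{ld}(K+A_+)\big].
\end{aligned}
$$
Sylvester's identity reduces each bracket to a log-determinant of a $2\times2$ matrix over the corner. The spectra involved stay in a fixed compact subset of $(0,\infty)$, so we may pass to the limit. After division by $\tau(P')$, the first two brackets both tend to $\log\det(1+\kappa G)$, and the third tends to $\log\det(1+GM_0)$.

By (B.3),
$$
\frac{F'-F}{\tau(P')}\le\log\frac s{s+v_0}+\log(s+v_0)-\log s+O(\delta)+o(1)=O(\delta)+o(1).
$$
This is at most $\eta$ for small $\delta$ and then small $\varepsilon$, which contradicts maximality.

**Step (iv): The final value.** We now have $Q=0$, so
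$$
I(J)+\eta\ge I(\Gamma)+\operatorname{ld}(J+\alpha(\Gamma))-\operatorname{ld}(\Gamma+\alpha(\Gamma)).
$$
The Golden–Thompson inequality and independence give
$$
\tau\big(e^{-u(J+\alpha(\Gamma))}\big)\le\tau\big(e^{-uJ}e^{-u\alpha(\Gamma)}\big)=\tau(e^{-uJ})\,\tau(e^{-u\alpha(\Gamma)}).
$$
Using $\log x=\int_0^\infty(e^{-u}-e^{-ux})\,du/u$, we obtain
$$
\operatorname{ld}(J+\alpha(\Gamma))\ge\int\operatorname{ld}(\lambda+\alpha(\Gamma))\,\mu(d\lambda).
$$
Also $I(\Gamma)\ge\tau(i(\Gamma))$ by Lemma 8(d). Hence $I(J)+\eta\ge\tau(\Psi(\Gamma))\ge\min\Psi$. Let $\eta\to0$. ∎

## Appendix C. Proofs of Theorems 1 and 2

*Proof of Theorem 1.* Take a minimizer $\gamma_*$ of $\Psi$ that satisfies (2). Apply Proposition 1 with $a=\alpha(\gamma_*)$ and $K=J$. Then $e=i'(\gamma_*)$, so the supremum in (3) is attained at $\gamma_*$. Since $\tau((J+a)^{-1}J)\to1-ae=e\gamma_*$, the right side of (3) tends to $\Psi(\gamma_*)$. Proposition 2 gives the reverse inequality. ∎

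*Proof of Theorem 2.* Theorem 1 applies to $sJ+h$, and the limit $\mathcal I(s,h)$ is concave. Locally in $(s,h)$, the minimum defining it may be taken over a fixed compact interval. Danskin's theorem gives
$$
\partial_s\mathcal I(1,0)=\int\frac{\lambda\,d\mu}{\lambda+a_*},\qquad\partial_h^+\mathcal I(1,0)=\int\frac{d\mu}{\lambda+a_*}.
$$
Derivatives of concave functions converge wherever the limit is differentiable. This proves the first assertion.

Put $C_*=(J+a_*)^{-1}$, and let $D$ be the projection onto the positive part of $C(J+h)-C_*$. Monotonicity of $C$, Proposition 1 and Theorem 1 give
$$
h\,\tau\big(C(J+h)D\big)\le I(J+hD)-I(J)\le h\,\tau(C_*D)+o(1).
$$
So that positive part has vanishing normalized trace. On the other hand,
$$
\liminf_p\tau(C(J+h))\ge\frac{\mathcal I(1,2h)-\mathcal I(1,h)}h\longrightarrow\lim_p\tau(C_*)\qquad(h\downarrow0).
$$
Hence $\tau|C(J+h)-C_*|$ vanishes in the iterated limit. The matrices are bounded, so the second assertion follows.

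Finally, $\mathcal I(\cdot,0)$ is differentiable off a countable set. At a point of differentiability, all minimizers give the same value of $\int\lambda(s\lambda+\alpha)^{-1}d\mu$. If $\mu\ne\delta_0$, they therefore give the same $\alpha$. ∎

## Appendix D. Supportive Result

**Lemma 8.** *Under Assumption 1, the following hold.*

*(a) $I$ is concave with derivative $D\mapsto\tau(C(K)D)$. The map $C$ is non-increasing, and $0\prec C\preceq\rho$.*

*(b) $A$ is non-decreasing and $A\succeq1/\rho$. For a regular prior, let $\sigma_j=-(\partial\log\pi/\partial\bar\theta)(\theta_j)$. Then $A\preceq E|\sigma_1|^2$ and $AC=E[\sigma(\theta-\hat\theta)^*]$.*

*(c) If $K'\succeq K$ or $K'\preceq K$, then $I(K')-I(K)\le\operatorname{ld}(K'+A(K))-\operatorname{ld}(K+A(K))$.*

*(d) $\tau(i(K))\le I(K)\le i(\tau(K))$.*

*(e) $I(K)$ is $W_2$-continuous in the prior, uniformly in $p$ and in $\|K\|\le L$.*

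*Proof.* (a) The derivative formula is from [PV06], and concavity in the Gram matrix is from [PP09]. Passing from $K$ to $K+D$ with $D\succeq0$ adds an independent observation, which can only reduce $C$. In particular, $\operatorname{mmse}(\|K\|)\preceq C(K)\preceq\rho$.

(b) Correct $\hat\theta$ linearly using the additional observation. This gives $C(K+D)\preceq(C(K)^{-1}+D)^{-1}$, which is the monotonicity of $A$. Also $A(0)=1/\rho$.

The observation is invariant under $(\theta,z)\mapsto(\theta+\delta,z-K^{1/2}\delta)$. Integration by parts therefore gives $E[(\sigma-K^{1/2}z)(\theta-\hat\theta)^*]=1$. Since $E[z(\theta-\hat\theta)^*]=-K^{1/2}C$, the stated identity follows. Cauchy–Schwarz gives $C\succeq(K+E|\sigma_1|^2)^{-1}$.

(c) Integrate (a) along the segment from $K$ to $K'$, using the monotonicity of $A$.

(d) The upper bound is the tangent inequality at the scalar matrix $\tau(K)$. For the lower bound, integrate
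$$
\tfrac d{ds}I(K\wedge s)=\tau\big(\mathbf 1\{K>s\}\,C(K\wedge s)\big)\ge\operatorname{mmse}(s)\,\tau(\mathbf 1\{K>s\}).
$$

(e) Couple $\theta$ and $\theta'$ optimally in each coordinate. Split the noise into independent parts with variances $1-\delta$ and $\delta$. Observe $K^{1/2}\theta'$ in the first and $K^{1/2}(\theta-\theta')$ in the second. Data processing gives
$$
I_\pi(K)\le I_{\pi'}\big(K/(1-\delta)\big)+L\,W_2(\pi,\pi')^2/\delta .
$$
Take $\delta=W_2(\pi,\pi')$, use (a), and exchange the two priors. ∎

## References

[AGZ10] G. Anderson, A. Guionnet, O. Zeitouni. *An Introduction to Random Matrices*. Cambridge University Press, 2010.

[BKM+19] J. Barbier, F. Krzakala, N. Macris, L. Miolane, L. Zdeborová. Optimal errors and phase transitions in high-dimensional generalized linear models. *PNAS*, 2019.

[BLLT20] P. Bartlett, P. Long, G. Lugosi, A. Tsigler. Benign overfitting in linear regression. *PNAS*, 2020.

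[BM19] J. Barbier, N. Macris. The adaptive interpolation method: a simple scheme to prove replica formulas in Bayesian inference. *Probab. Theory Related Fields*, 2019.

[BMMK18] J. Barbier, N. Macris, A. Maillard, F. Krzakala. The mutual information in random linear estimation beyond i.i.d. matrices. *ISIT*, 2018.

[Bon11] D. Bontemps. Bernstein–von Mises theorems for Gaussian regression with increasing number of regressors. *Ann. Statist.*, 2011.

[BPPS13] R. Bustin, M. Payaró, D. Palomar, S. Shamai. On MMSE crossing properties and implications in parallel vector Gaussian channels. *IEEE Trans. Inf. Theory*, 2013.

[CMX22] H.-B. Chen, J.-C. Mourrat, J. Xia. Statistical inference of finite-rank tensors. *Ann. H. Lebesgue*, 2022.

[DLS23] R. Dudeja, Y. M. Lu, S. Sen. Universality of approximate message passing with semirandom matrices. *Ann. Probab.*, 2023.

[DS14] A. De, R. Servedio. Efficient deterministic approximate counting for low-degree polynomial threshold functions. *STOC*, 2014.

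[DSL24] R. Dudeja, S. Sen, Y. M. Lu. Spectral universality in regularized linear regression with nearly deterministic sensing matrices. *IEEE Trans. Inf. Theory*, 2024. arXiv:2208.02753.

[Gho99] S. Ghosal. Asymptotic normality of posterior distributions in high-dimensional linear models. *Bernoulli*, 1999.

[GJKP26] N. Gorini, C. Jones, D. Kunisky, L. Pesenti. Universality of first-order methods on random and deterministic matrices. arXiv:2604.11729.

[GWSV11] D. Guo, Y. Wu, S. Shamai, S. Verdú. Estimation in Gaussian noise: properties of the minimum mean-square error. *IEEE Trans. Inf. Theory*, 2011.

[HMP24] R. Herry, D. Malicet, G. Poly. Limit distributions for polynomials with independent and identically distributed entries. arXiv:2412.06749.

[Jan97] S. Janson. *Gaussian Hilbert Spaces*. Cambridge University Press, 1997.

[LDM25] S. Lee, N. Deb, S. Mukherjee. CLT in high-dimensional Bayesian linear regression with low SNR. Preprint, 2025.

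[LFSW24] Y. Li, Z. Fan, S. Sen, Y. Wu. Random linear estimation with rotationally-invariant designs: asymptotics at high temperature. *IEEE Trans. Inf. Theory*, 2024. arXiv:2212.10624.

[MV89] W. Metzner, D. Vollhardt. Correlated lattice fermions in $d=\infty$ dimensions. *Phys. Rev. Lett.*, 1989.

[NP05] D. Nualart, G. Peccati. Central limit theorems for sequences of multiple stochastic integrals. *Ann. Probab.*, 2005.

[OW01] M. Opper, O. Winther. Adaptive and self-averaging Thouless–Anderson–Palmer mean-field theory for probabilistic modeling. *Phys. Rev. E*, 2001.

[Pop14] S. Popa. Independence properties in subalgebras of ultraproduct II$_1$ factors. *J. Funct. Anal.*, 2014.

[PP09] M. Payaró, D. Palomar. Hessian and concavity of mutual information, differential entropy, and entropy power in linear vector Gaussian channels. *IEEE Trans. Inf. Theory*, 2009.

[PV06] D. Palomar, S. Verdú. Gradient of mutual information in linear vector Gaussian channels. *IEEE Trans. Inf. Theory*, 2006.

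[RP19] G. Reeves, H. Pfister. The replica-symmetric prediction for random linear estimation with Gaussian matrices is exact. *IEEE Trans. Inf. Theory*, 2019.

[Sov67] P. Soven. Coherent-potential model of substitutional disordered alloys. *Phys. Rev.*, 1967.

[TCVS13] A. Tulino, G. Caire, S. Verdú, S. Shamai. Support recovery with sparsely sampled free random matrices. *IEEE Trans. Inf. Theory*, 2013.

[TUK06] K. Takeda, S. Uda, Y. Kabashima. Analysis of CDMA systems that are characterized by eigenvalue spectrum. *Europhys. Lett.*, 2006.

[Voi91] D. Voiculescu. Limit laws for random matrices and free products. *Invent. Math.*, 1991.

[WI23] T. Wakayama, M. Imaizumi. Bayesian analysis for over-parameterized linear model via effective spectra. arXiv:2305.15754.

[WZF24] T. Wang, X. Zhong, Z. Fan. Universality of approximate message passing algorithms and tensor networks. *Ann. Appl. Probab.*, 2024.
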